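\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\def\phi{\varphi}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\discrep}{discrep}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
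\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{cl}{Claim}
\numberwithin{equation}{section}

\title[Geometric reducedness and Bertini theorems]{Geometric reducedness of exceptional divisors and Bertini theorems for $F$-pure singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$F$-singularities; discrepancies; imperfect fields; Bertini theorems}
\subjclass[2020]{13A35, 14B05, 14E30, 14G17}

\begin{document}

\begin{abstract}
We show that the log discrepancy of a divisor over an $F$-pure singularity bounds its inseparability over the residue field. The bound is sharp and holds in every dimension and every positive characteristic. In particular, divisors of negative discrepancy are geometrically reduced, and so are crepant divisors over strongly $F$-regular singularities. By the same method, we prove that a general hyperplane section of an $F$-pure klt or canonical variety is again klt or canonical. The corresponding statement for terminal singularities holds for strongly $F$-regular varieties and fails for $F$-pure ones. Resolution of singularities is not assumed.
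\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By a theorem of Hara and Watanabe \cite{HW02}, $\Q$-Gorenstein $F$-pure singularities are log canonical (lc), and strongly $F$-regular ones are Kawamata log terminal (klt). Discrepancies are nevertheless harder to use in characteristic $p$ than in characteristic zero, because generic smoothness fails. An exceptional divisor can be inseparable over its center. Its discrepancy may then drop when the residue field is extended or the variety is cut by a general hyperplane.

Kawakami and Sato \cite{KS26} discovered that Frobenius splittings restrict this behavior on surfaces. They showed that the exceptional curves on the minimal resolution of an $F$-pure surface singularity are geometrically reduced, except possibly for rational double points that are not strongly $F$-regular. This is the main step in their extension of Hara's classification \cite{Har98} to imperfect residue fields, and it enters their extension theorem for one-forms \cite{KS25}. Their proof goes through the list of lc dual graphs and treats $p=2$, $p=3$, and $p>3$ separately.

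Our first result shows that their theorem is a case of an inequality valid in all dimensions. For a finitely generated extension $L/\kappa$ of $F$-finite fields, put
\[
\iota(L/\kappa)\coloneqq\dim_L\ker\bigl(\Omega_\kappa\otimes_\kappa L\to\Omega_L\bigr),
\]
where the differentials are taken over $\mathbb F_p$. This integer vanishes exactly when $L$ is separable, that is, geometrically reduced, over $\kappa$. We write $A_{X,\Delta}(E)$ for the log discrepancy of a divisor $E$ and $\kappa(E)$ for its function field.

\begin{theo}\label{thm:A}
Let $(R,\m,\kappa)$ be a Noetherian $F$-finite normal local domain of characteristic $p>0$, and let $(X=\Spec R,\Delta)$ be a sharply $F$-pure pair with standard coefficients. Then every divisor $E$ over $X$ with center $\m$ satisfies
\[
\iota(\kappa(E)/\kappa)\le A_{X,\Delta}(E).
\]
The inequality is strict if $(X,\Delta)$ is strongly $F$-regular, or if $(p-1)(K_X+\Delta)$ is not Cartier. In particular, $E$ is geometrically reduced over $\kappa$ in each of the following cases:
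\begin{enumerate}[label=\textup{(\arabic*)}]
\item The discrepancy of $E$ is negative.
\item The discrepancy of $E$ is zero and $(X,\Delta)$ is strongly $F$-regular.
\end{enumerate}
\end{theo}

On the minimal resolution of a surface singularity, all exceptional curves have negative discrepancy, except for rational double points, where the discrepancies are zero. Thus Theorem~\ref{thm:A} recovers the result of \cite{KS26} without any classification. For every $p$, equality occurs with every positive integral value (Example~\ref{eg:sharp}). The hypothesis cannot be weakened to log canonicity, as the non-$F$-pure twisted cusp in \cite[Section 4]{KS26} shows.

Our second result concerns hyperplane sections. Sato \cite[Question 1.1]{Sat23} asked whether lc, klt, canonical, and terminal singularities are inherited by general hyperplane sections in characteristic $p$. For threefolds, Sato and Takagi \cite{ST20} settled the terminal and canonical cases, and the klt case for $p>5$. Sato \cite{Sat23} then settled the klt and lc cases for $p>3$. In arbitrary dimension, Schwede and Zhang \cite{SZ13} proved that $F$-purity and strong $F$-regularity pass to general hyperplane sections. This makes the sections lc and klt, respectively, but does not compare their discrepancies with those of the original variety. We answer the question for $F$-pure varieties of any dimension.

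\begin{theo}\label{thm:B}
Let $X\subseteq\PP^N_k$ be a quasi-projective variety of dimension at least two over an algebraically closed field of characteristic $p>0$. Let $(X,\Delta)$ be a klt pair with standard coefficients that is sharply $F$-pure outside finitely many closed points, and let $H$ be a general hyperplane section.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The pair $(H,\Delta|_H)$ is klt, and
\[
\discrep(H,\Delta|_H)\ge\min\{0,\discrep(X,\Delta)\}.
\]
In particular, if $(X,\Delta)$ is canonical, then so is $(H,\Delta|_H)$.
\item If $(X,\Delta)$ is terminal, and strongly $F$-regular outside finitely many closed points, then $(H,\Delta|_H)$ is terminal.
\end{enumerate}
\end{theo}

The stronger hypothesis in (2) is needed: in characteristic $3$, the Bertini theorem fails for $F$-pure terminal varieties (Example~\ref{eg:terminal}). There is also a version of (1) for fibrations.

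\begin{theo}\label{thm:C}
Let $f\colon X\to T$ be a proper morphism of varieties over an algebraically closed field of characteristic $p>0$ with $f_*\sO_X=\sO_T$. Let $(X,\Delta)$ be a globally sharply $F$-split klt pair with standard coefficients. Then a general fiber $(X_s,\Delta_s)$ is a klt pair, and $\discrep(X_s,\Delta_s)\ge\min\{0,\discrep(X,\Delta)\}$.
\end{theo}

We do not know whether the $F$-purity hypothesis in Theorem~\ref{thm:B} can be removed when $p$ is large compared with $\dim X$.

The proofs rest on one observation. Suppose that the residue of $t\in R$ is not a $p$th power. Then a Frobenius splitting can be modified to a map $\phi$ with $\phi(t^{p-1})=1$ and $\phi(t^i)=0$ for $0\le i<p-1$. It follows that $\phi((t-g^p)^{p-1})=1$ for \emph{every} rational function $g$, and hence
\[
\ord_E(t-g^p)\le A_{X,\Delta}(E).
\]
A version with several elements gives Theorem~\ref{thm:A}. The same inequality bounds the conductor of an inseparable base change, so that negative discrepancies are unchanged on a geometric generic fiber (Theorem~\ref{thm:basechange}). The ascent of $F$-purity itself along such base changes is known \cite{Abe01,SZ13,GLP15}, and was recently applied to differential forms by Kawakami \cite{Kaw26}.

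One usually passes from the geometric generic fiber to closed fibers by spreading out a log resolution. We instead take a limit of divisorial valuations on closed fibers, and use the Frobenius splitting to show that the limit is an Abhyankar valuation (Proposition~\ref{prop:spread}).

Section~\ref{sec:prelim} relates Frobenius splittings to log discrepancies. Theorem~\ref{thm:A} is proved in Section~\ref{sec:reduced}. Section~\ref{sec:fibers} compares the generic, geometric generic, and closed fibers of a family. Section~\ref{sec:bertini} contains the proofs of Theorems~\ref{thm:B} and~\ref{thm:C} and the counterexample.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and terminology}
All schemes are Noetherian and $F$-finite of characteristic $p>0$.
\begin{itemize}
\item A \emph{pair} $(X,\Delta)$ consists of a normal integral scheme and an effective $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier. The \emph{standard coefficients} are $1$ and the numbers $1-1/m$ with $m\in\Z_{>0}$.
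\item A \emph{divisor over $X$} is a prime divisor $E$ on a normal proper birational model. Its \emph{center} is the image of its generic point. The log discrepancy $A_{X,\Delta}(E)$ is the discrepancy plus one, and $\discrep(X,\Delta)$ is the infimum of the discrepancies of the exceptional divisors. The terms \emph{lc, klt, canonical}, and \emph{terminal} are as in \cite[Definition 2.8]{Kol13}.
\item We call $(X,\Delta)$ \emph{globally sharply $F$-split} if $\sO_X\to F^e_*\sO_X(\lceil(p^e-1)\Delta\rceil)$ splits for some $e>0$, and \emph{sharply $F$-pure} if this holds at every local ring. For \emph{strong $F$-regularity}, see \cite[Section 2.2]{KS26}.
\item An additive map $\phi$ is \emph{$p^{-1}$-linear} if $\phi(a^pb)=a\phi(b)$.
\end{itemize}

\subsection{Frobenius splittings and log discrepancies}
Let $R$ be a normal domain with fraction field $K$, either local or of finite type over a field, and let $(X=\Spec R,\Delta)$ be a pair. We regard the elements of
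\[
\sC(R,\Delta)\coloneqq\Hom_R\bigl(F_*R(\lceil(p-1)\Delta\rceil),R\bigr)
\]
as $p^{-1}$-linear maps $K\to K$. We say that $(R,\Delta)$ is \emph{$F$-pure at level one} if $\phi(1)=1$ for some $\phi\in\sC(R,\Delta)$.

Let $0\ne\phi\in\Hom_R(F_*R,R)$, and let $E$ be a divisor over $X$ with valuation ring $V$. If $\Phi$ generates the $F_*V$-module $\Hom_V(F_*V,V)$, then $\phi=\Phi(g\,\cdot\,)$ for some $g\in K^\times$. Put $c_E(\phi)=\ord_E(g)/(p-1)$, and let $\Delta_\phi=\sum c_E(\phi)E$, where the sum is over the prime divisors on $X$. Then $\phi\in\sC(R,\Delta)$ if and only if $\Delta_\phi\ge\Delta$. By Frobenius duality, $(p-1)(K_X+\Delta_\phi)\sim0$ and
\begin{equation}\label{eq:crepant}
A_{X,\Delta_\phi}(E)=1-c_E(\phi)
\end{equation}
for every divisor $E$ over $X$; see \cite[Section 7.2]{BS13} or \cite[proof of Theorem 3.3]{HW02}.

\begin{lem}\label{lem:levelone}
Suppose that $(R,\m)$ is local of positive dimension and that $(X,\Delta)$ is sharply $F$-pure with standard coefficients.
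\begin{enumerate}[label=\textup{(\arabic*)}]
\item The pair $(R,\Delta)$ is $F$-pure at level one.
\item Assume that $(X,\Delta)$ is strongly $F$-regular or that $(p-1)(K_X+\Delta)$ is not Cartier. Then there are $0\ne h\in\m$ and $N\in\Z_{>0}$ such that $(R,\Delta+\frac1N\Div(h))$ is $F$-pure at level one.
\end{enumerate}
\end{lem}
\begin{proof}
We argue for (1) as in \cite[Section 2.2]{KS26}. For $a=1-1/m$ we have $\lceil(p^e-1)a\rceil=\lfloor p^ea\rfloor$. Hence $p^{e-1}\lceil(p-1)a\rceil\le\lceil(p^e-1)a\rceil$, and this also holds for $a=1$. So the split map $\sO_X\to F^e_*\sO_X(\lceil(p^e-1)\Delta\rceil)$ factors through $F_*\sO_X(\lceil(p-1)\Delta\rceil)$. The same argument applies to global splittings.

For (2), take $\phi\in\sC(R,\Delta)$ with $\phi(1)=1$. The divisor $\Delta_\phi-\Delta$ is effective and $\Q$-Cartier. If it is nonzero, it has the required form. Otherwise $(p-1)(K_X+\Delta)$ is Cartier, so $(X,\Delta)$ is strongly $F$-regular. In this case $\phi^e$ generates $\Hom_R(F^e_*R((p^e-1)\Delta),R)$ for every $e$, and strong $F$-regularity gives $\phi^e(\m)\not\subseteq\m$ for some $e$. Thus $\phi(\m)\not\subseteq\m$, and $\phi(h)=1$ for some $h\in\m$. The map $\phi(h\,\cdot\,)$ proves the assertion with $N=p-1$.
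\end{proof}

For a real valuation $v$ of $K$ and a nonzero $p^{-1}$-linear map $\phi\colon K\to K$, set
\begin{equation}\label{eq:aphi}
a_\phi(v)\coloneqq\frac1{p-1}\sup\bigl\{v(f)-p\,v(\phi(f))\bigm| f\in K,\ \phi(f)\ne0\bigr\}.
\end{equation}
This is a variant of Canton's log discrepancy \cite{Can17}. It is homogeneous in $v$, and
\begin{equation}\label{eq:twist}
a_{\phi(g\,\cdot\,)}(v)=a_\phi(v)-\frac{v(g)}{p-1}\qquad(g\in K^\times).
\end{equation}

\begin{lem}\label{lem:logdisc}
Let $0\ne\phi\in\sC(R,\Delta)$, and let $E$ be a divisor over $X$. Then
\[
A_{X,\Delta}(E)=a_\phi(\ord_E)+\ord_E(\Delta_\phi-\Delta).
\]
In particular, if $f\in K$ satisfies $\phi(f)=1$, then $\ord_E(f)\le(p-1)A_{X,\Delta}(E)$.
\end{lem}
\begin{proof}
Let $V$ and $\Phi$ be as above, and let $\pi$ be a uniformizer of $V$. Since $\Phi(\pi^nV)=\pi^{\lfloor n/p\rfloor}V$ for all $n\in\Z$, we have $a_\Phi(\ord_E)=1$. By \eqref{eq:twist} and \eqref{eq:crepant}, it follows that $a_\phi(\ord_E)=A_{X,\Delta_\phi}(E)$. This gives the formula. The last assertion follows because $\Delta_\phi-\Delta$ is effective and $\Q$-Cartier.
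\end{proof}

\subsection{Two ascent lemmas}
The first lemma is standard when a log resolution exists. We include a proof that does not need one.

\begin{lem}\label{lem:smooth}
Let $(X,\Delta)$ be a klt pair of finite type over an algebraically closed field $k$. Let $X'$ be either $X\times W$ for a smooth variety $W$, or $X_\Lambda$ for an algebraically closed field $\Lambda\supseteq k$, and let $\Delta'$ be the pullback of $\Delta$. Then the log discrepancy of an exceptional divisor over $(X',\Delta')$ is either greater than one or equal to that of an exceptional divisor over $(X,\Delta)$. In particular, $(X',\Delta')$ is klt.
\end{lem}
\begin{proof}
A divisor over $X_\Lambda$ is defined over the function field of some smooth $k$-variety, so it suffices to treat $X'=X\times W$. Let $E'$ be exceptional over $X'$. If $\ord_{E'}$ is trivial on $k(X)$, then its center is a smooth point outside $\Supp\Delta'$, and the log discrepancy is at least two. Otherwise, $\ord_{E'}$ restricts to $m\ord_E$, where $m\ge1$ and $E$ is a divisor on a model $Y$ of $X$. Computing over the generic point of $E$, we get
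\[
A_{X',\Delta'}(E')=mA_{X,\Delta}(E)+A_{Y\times W,E\times W}(E').
\]
The last term is a positive integer unless $E'=E\times W$.
\end{proof}

The second lemma comes from the work of Aberbach \cite{Abe01} and Schwede--Zhang \cite{SZ13}.

\begin{lem}\label{lem:ascent}
Let $(R,\m)\to S$ be a flat local homomorphism with $R$ normal and $S/\m S$ regular, and let $D$ be an effective Weil divisor on $\Spec R$. If $R\to F_*R(D)$ splits, then so does $S\to F_*(R(D)\otimes_RS)$.
\end{lem}
\begin{proof}
Let $z_1,\dots,z_n\in S$ lift a regular system of parameters of $S/\m S$, and put $z=z_1\cdots z_n$ and $M=H^n_{(z_1,\dots,z_n)}(S)$. Let $I$ be the injective hull of $R/\m$, with socle generator $u$. By \cite[Lemma 7.10]{HH94}, the injective hull of the residue field of $S$ is $I\otimes_RM$, with socle generator $u\otimes[1/z]$. We must show that its Frobenius image
\[
(1\otimes u^p)\otimes[1/z^p]\in(R(D)\otimes_RF^*I)\otimes_RM
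\]
is nonzero. The first factor is nonzero by hypothesis. The map $R\to M$ sending $1$ to $[1/z^p]$ is pure, because $S/(z_1^p,\dots,z_n^p)$ is faithfully flat over $R$ and embeds in $M$ with $R$-flat cokernel. This proves the assertion.
\end{proof}

\section{Geometric reducedness of exceptional divisors}\label{sec:reduced}

In this section, $(R,\m,\kappa)$ is a normal local domain and $(X=\Spec R,\Delta)$ is a pair.

\subsection{Splittings adapted to a \texorpdfstring{$p$}{p}-basis}
For $t_1,\dots,t_r\in R$ and a multi-index $I\in\{0,\dots,p-1\}^r$, we write $t^I$ for the corresponding monomial. We put $I_0=(p-1,\dots,p-1)$.

\begin{lem}\label{lem:key}
Suppose that $(R,\Delta)$ is $F$-pure at level one, and let $t_1,\dots,t_r\in R$ lift a $p$-basis of $\kappa$. Then there is $\phi\in\sC(R,\Delta)$ such that $\phi(t^{I_0})=1$ and $\phi(t^I)=0$ for $I\ne I_0$.
\end{lem}
\begin{proof}
Choose $\psi\in\sC(R,\Delta)$ with $\psi(1)=1$. We claim that the matrix $G=(\psi(t^It^J))_{I,J}$ is invertible over $R$. If not, there are $c_J\in R$, not all in $\m$, with $\sum_Jc_J\psi(t^It^J)\in\m$ for every $I$. Put $u=\sum_Jc_J^pt^J$. Then $\psi(t^Iu)\in\m$ for every $I$, and so $\psi(bu)\in\m$ for every $b\in R^p[t_1,\dots,t_r]$. The residues of the $t^J$ are linearly independent over $\kappa^p$, so $u$ is a unit. Taking $b=(u^{-1})^pu^{p-1}$ gives $1=\psi(1)\in\m$, a contradiction.

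We can therefore find $c_J\in R$ such that $\sum_Jc_J\psi(t^It^J)$ is $1$ for $I=I_0$ and $0$ otherwise. The map $\phi=\psi(u\,\cdot\,)$ with $u=\sum_Jc_J^pt^J$ has the required values.
\end{proof}

\begin{thm}\label{thm:inequality}
If $(R,\Delta)$ is $F$-pure at level one, then $\iota(\kappa(E)/\kappa)\le A_{X,\Delta}(E)$ for every divisor $E$ over $X$ with center $\m$.
\end{thm}
\begin{proof}
Let $V$ be the valuation ring of $E$, and put $L=\kappa(E)$. Take $t_1,\dots,t_r$ and $\phi$ as in Lemma~\ref{lem:key}. The differentials $d\bar t_i$ form a basis of $\Omega_\kappa$. Reorder them so that $d\bar t_1,\dots,d\bar t_s$ form a basis of the image of $\Omega_\kappa\otimes_\kappa L$ in $\Omega_L$. Then $\iota(L/\kappa)=r-s$.

For $j>s$, we have $\bar t_j\in L^p(\bar t_1,\dots,\bar t_s)$ by the correspondence between differential bases and $p$-bases \cite[Section 26]{Mat86}. Hence there is $w_j\in V^p[t_1,\dots,t_s]$ with $\ord_E(t_j-w_j)\ge1$. Set
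\[
f=(t_1\cdots t_s)^{p-1}\prod_{j>s}(t_j-w_j)^{p-1}.
\]
Expand $f$ in powers of $t_{s+1},\dots,t_r$. The leading term is $t^{I_0}$. In every other term, some $t_j$ with $j>s$ has exponent less than $p-1$, and the coefficient lies in $V^p[t_1,\dots,t_s]$. Thus $f-t^{I_0}$ is a $V^p$-linear combination of the $t^I$ with $I\ne I_0$, and $\phi(f)=1$. Lemma~\ref{lem:logdisc} now gives
\[
(p-1)(r-s)\le\ord_E(f)\le(p-1)A_{X,\Delta}(E).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The inequality follows from Lemma~\ref{lem:levelone}(1) and Theorem~\ref{thm:inequality}. In the two cases where strictness is asserted, apply Theorem~\ref{thm:inequality} to the pair of Lemma~\ref{lem:levelone}(2). Since $h\in\m$, we obtain
\[
\iota(\kappa(E)/\kappa)\le A_{X,\Delta}(E)-\tfrac1N\ord_E(h)<A_{X,\Delta}(E).
\]
Assertions (1) and (2) follow because $\iota(\kappa(E)/\kappa)$ is an integer.
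\end{proof}

\subsection{Sharpness and a converse}

\begin{eg}\label{eg:sharp}
Fix $c\ge1$, and let $\kappa=\mathbb F_p(t_{ij})$, where $0\le i\le p$ and $1\le j\le c$. Let $R$ be the local ring at the origin of
\[
\kappa[x_{ij}]/(f_1,\dots,f_c),\qquad f_j=\sum_{i=0}^pt_{ij}x_{ij}^p+\prod_{i=0}^px_{ij}.
\]
It is a local ring of a product of normal hypersurfaces over $\mathbb F_p$, so it is normal. It is $F$-pure by Fedder's criterion, since $(f_1\cdots f_c)^{p-1}\equiv\prod x_{ij}^{p-1}$ modulo $(x_{ij}^p)$. The exceptional divisor $E$ of the blow-up of the origin is the integral complete intersection defined by the forms $\sum_it_{ij}x_{ij}^p$. Its log discrepancy is $c(p+1)-cp=c$. In $\Omega_{\kappa(E)}$ we have the $c$ independent relations $\sum_i(x_{ij}/x_{0j})^p\,dt_{ij}=0$. Hence both sides of the inequality in Theorem~\ref{thm:A} equal $c$. For $p=2$ and $c=1$, the ring $R$ is a rational double point.
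\end{eg}

It is shown in \cite[Section 4]{KS26} that geometric reducedness characterizes $F$-purity among cusps and twisted cusps. The following is an analogue in arbitrary dimension.

\begin{prop}\label{prop:cusp}
Assume that $(p-1)(K_X+\Delta)$ is Cartier. Let $\mu\colon Y\to X$ be a normal proper birational model, and write $K_Y+\Delta_Y=\mu^*(K_X+\Delta)$. Suppose that $Y$ has a regular closed point $y$ at which $\Delta_Y=\Div(y_1\cdots y_d)$ for a regular system of parameters $y_1,\dots,y_d$ with $d\ge1$. Then the following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $(X,\Delta)$ is sharply $F$-pure.
\item Every divisor with center $\m$ and log discrepancy zero is geometrically reduced over $\kappa$.
\item $\kappa(y)$ is separable over $\kappa$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $(p-1)\Delta$ is integral, the factorization in the proof of Lemma~\ref{lem:levelone}(1) exists. So (1) implies (2) by Theorem~\ref{thm:inequality}. The blow-up of $y$ gives a divisor of log discrepancy zero whose function field contains $\kappa(y)$. Thus (2) implies (3).

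Assume (3), and choose $\phi$ with $\Delta_\phi=\Delta$. By \eqref{eq:crepant}, we have $\phi=\Phi((y_1\cdots y_d)^{p-1}\,\cdot\,)$ for a generator $\Phi$ of $\Hom(F_*\sO_{Y,y},\sO_{Y,y})$. Hence $\phi$ induces a nonzero $p^{-1}$-linear map on $\kappa(y)$. Since $\kappa(y)/\kappa$ is finite and separable, $\kappa$ spans $\kappa(y)$ over $\kappa(y)^p$, so this map does not vanish on $\kappa$. Therefore $\phi(R)\not\subseteq\m$, which proves (1).
\end{proof}

\section{Discrepancies of fibers}\label{sec:fibers}

\subsection{Inseparable base change}
In this subsection, $k$ is an $F$-finite field with algebraic closure $\bar k$, and $(X,\Delta)$ is a pair essentially of finite type over $k$. We put $D=\lceil(p-1)\Delta\rceil$.

\begin{defn}\label{def:relative}
We say that $(X,\Delta)$ is \emph{$F$-pure over $k$} if the relative Frobenius map $\sO_{X^{(p)}}\to F_{X/k*}\sO_X(D)$ splits locally. Explicitly, for every local ring $R$ of $X$ there is an additive map $\sigma\colon R(D)\to R\otimes_{k,F}k$ such that
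\[
\sigma(1)=1,\qquad\sigma(a^pcf)=(a\otimes c)\sigma(f)\qquad(a\in R,\ c\in k).
\]
\end{defn}

The relative Frobenius commutes with base change. Hence the condition passes to $(X_\ell,\Delta_\ell)$ for every finite extension $\ell/k$ such that $X_\ell$ is normal and integral. Moreover, every $p^{-1}$-linear map $\lambda\colon k\to k$ extends to the element $(\mathrm{id}\otimes\lambda)\circ\sigma$ of $\sC(R,\Delta)$.

The next lemma is essentially contained in \cite[Section 2]{GLP15}.

\begin{lem}\label{lem:global}
If $H^0(X,\sO_X)=k$ and $\sO_X\to F_*\sO_X(D)$ splits globally, then $(X,\Delta)$ is $F$-pure over $k$.
\end{lem}
\begin{proof}
A global splitting $\psi$ maps $k$ onto $k$, so $(c,c')\mapsto\psi(cc')^p$ is a perfect $k^p$-bilinear pairing on $k$. Let $(e_i)$ and $(e_i^*)$ be dual bases, and set $\sigma(f)=\sum_i\psi(e_if)\otimes e_i^*$. We have $\sum_ice_i\otimes e_i^*=\sum_ie_i\otimes ce_i^*$ in $k\otimes_{k^p}k$ for every $c\in k$, which gives the required linearity. Finally, $\sigma(1)=1\otimes\sum_i\psi(e_i)^pe_i^*=1$.
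\end{proof}

\begin{thm}\label{thm:basechange}
Suppose that $X$ is geometrically irreducible and that $(X,\Delta)$ is $F$-pure over $k$. Then $X_{\bar k}$ is normal. Let $\bar E$ be a divisor over $X_{\bar k}$, and let $E$ be the divisor over $X$ below it. If one of $A_{X,\Delta}(E)$ and $A_{X_{\bar k},\Delta_{\bar k}}(\bar E)$ is less than one, then they are equal, and $\ord_{\bar E}$ restricts to $\ord_E$.
\end{thm}
\begin{proof}
The divisor $\bar E$ is defined over a finite extension of $k$, which we may take to be a separable extension of a purely inseparable one. \'Etale base change preserves normality and log discrepancies, and it is unramified along every divisor. By induction on the degree, it therefore suffices to prove the assertions with $\bar k$ replaced by $\ell=k(\tau)$, where $\tau^p=t\in k\setminus k^p$.

Let $K$ be the function field of $X$. Fix a divisor $E$ over $X$ with valuation ring $V$ and uniformizer $\pi$, and put $A=A_{X,\Delta}(E)$. Let $R$ be the local ring at the center of $E$. Choose a $p^{-1}$-linear map $k\to k$ that sends $t^{p-1}$ to $1$ and kills $1,t,\dots,t^{p-2}$, and extend it to $\phi\in\sC(R,\Delta)$. Then $\phi((t-g^p)^{p-1})=1$ for every $g\in K$. In particular $t\notin K^p$, so $X_\ell$ is integral. By Lemma~\ref{lem:logdisc},
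\begin{equation}\label{eq:rho}
0\le\rho\coloneqq\max_{g\in K}\ord_E(t-g^p)\le A.
\end{equation}

Take $g$ attaining the maximum. Then $g\in V$ and $V\otimes_k\ell=V[z]$, where $z=\tau-g$ and $\ord_E(z^p)=\rho$. Let $V'$ be the normalization of $V[z]$. It is the valuation ring of the unique divisor $E'$ above $E$. Let $e$ be its ramification index over $V$, and let $\gamma$ be the order along $E'$ of the conductor of $V[z]\subseteq V'$.

\textbf{Case 1:} $\rho=pd$ for an integer $d$. By maximality of $\rho$, the residue of the unit $z^p/\pi^{pd}$ is not a $p$th power. Hence $V'=V[z/\pi^d]$, so $e=1$ and $\gamma=(p-1)d$.

\textbf{Case 2:} $p\nmid\rho$. Then $e=p$, the residue field is unchanged, and the value semigroup of $V[z]$ is generated by $p$ and $\rho$. Hence $\gamma=(p-1)(\rho-1)$.

If $E$ is a prime divisor on $X$, then $\rho\le A\le1$, so $\gamma=0$. Thus $X_\ell$ is regular in codimension one. It satisfies $(S_2)$ by flat base change, so it is normal.

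Now let $E$ be arbitrary, and put $A'=A_{X_\ell,\Delta_\ell}(E')$. Dualizing sheaves commute with field extension, and normalization subtracts the conductor from the canonical divisor. Therefore $A'-1=e(A-1)-\gamma$. Using \eqref{eq:rho}, we obtain
\[
A'=A-(p-1)d\ge d\quad\text{in Case 1},\qquad
A'=pA-(p-1)\rho\ge\rho\quad\text{in Case 2}.
\]
If $\rho>0$, then both $A$ and $A'$ are at least one. If $\rho=0$, then $e=1$ and $A'=A$.
\end{proof}

\subsection{From the geometric generic fiber to closed fibers}
Let $K$ be a finitely generated field of transcendence degree $d$ over an algebraically closed field $\Lambda$. Let $w$ be a real valuation of $K$ trivial on $\Lambda$, with value group $\Gamma$ and residue field $L$. Then $\dim_\Q(\Gamma\otimes\Q)+\operatorname{trdeg}_\Lambda L\le d$, and $w$ is called \emph{Abhyankar} if equality holds. The link between this condition and the defect of $K/K^p$, used at the end of the next proof, is due to Datta and Smith \cite{DS16}.

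\begin{lem}\label{lem:abhyankar}
If the supremum in \eqref{eq:aphi} is attained for $w$ and some nonzero $p^{-1}$-linear map $\phi\colon K\to K$, then $w$ is Abhyankar.
\end{lem}
\begin{proof}
Suppose that it is attained at $f_0$. Replacing $\phi$ by $\phi(f_0\,\cdot\,)/\phi(f_0)$, we may assume that $\phi(1)=1$ and $w(f)\le p\,w(\phi(f))$ for all $f$.

Choose elements $y_i\in K$ whose values represent $\Gamma/p\Gamma$, and elements $z_j$ of value zero whose residues form a basis of $L$ over $L^p$. Let $U$ be the $K^p$-span of the products $y_iz_j$. Every $f\in K^\times$ can be written as $u+f'$ with $u\in U$ and $w(f')>w(f)$.

Assume that $U\ne K$. By counting dimensions over $K^p$, there is $x\ne0$ with $\phi(xU)=0$. Write $1/x=u+f'$ as above. Then $w(xf')>0$, so $1=\phi(1)=\phi(xf')$ has positive value, which is absurd. Hence $U=K$, and
\[
p^d=[K:K^p]\le[\Gamma:p\Gamma]\,[L:L^p]\le p^{\dim_\Q(\Gamma\otimes\Q)+\operatorname{trdeg}_\Lambda L}.\qedhere
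\]
\end{proof}

We use the following consequence of the theorem of Knaf and Kuhlmann \cite[Theorem 1.1]{KK05}. If an Abhyankar valuation $w$ is centered on a $\Lambda$-variety with function field $K$, then there is a birational model over that variety on which the center of $w$ is a smooth point $y$, with regular parameters $y_1,\dots,y_r$ whose values are linearly independent over $\Q$. In particular, $w$ is the monomial valuation at $y$ with these weights.

The limit argument below is modeled on the compactness arguments of \cite{JM12} and \cite{Can17}, where the variety is fixed.

\begin{prop}\label{prop:spread}
Let $f\colon X\to T$ be a dominant morphism of varieties over an algebraically closed field $k$, and let $(X,\Delta)$ be a pair. Assume that the generic fiber is geometrically irreducible, klt, and $F$-pure over $k(T)$. Then the geometric generic fiber $(X_{\bar\eta},\Delta_{\bar\eta})$ and a general closed fiber $(X_s,\Delta_s)$ are klt pairs, and
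\[
\discrep(X_s,\Delta_s)\ge\min\{0,\discrep(X_{\bar\eta},\Delta_{\bar\eta})\}\ge\min\{0,\discrep(X,\Delta)\}.
\]
If $(X_{\bar\eta},\Delta_{\bar\eta})$ is terminal, then so is $(X_s,\Delta_s)$.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:basechange}, the geometric generic fiber is a klt pair, the second inequality holds, and the horizontal components of $\Delta$ have geometrically reduced generic fibers.

\textbf{Step 1: Spreading out the splitting.}
We may shrink $T$ and work on the members of a finite affine cover of $X$. So assume that $T=\Spec C$ is smooth, that $X=\Spec R$, that $f$ is flat with geometrically normal and integral fibers, and that $\Delta$ has no vertical component. We may also assume that the splitting in Definition~\ref{def:relative} is induced by a splitting $\sigma\colon R\to R\otimes_{C,F}C$ of the relative Frobenius.

On the smooth locus of $f$, the map $\sigma$ corresponds to a section of $\omega_{X/T}^{1-p}$, compatibly with base change. Write its divisor as $(p-1)\Delta_\sigma$. Then $\Delta_\sigma-\Delta$ is effective and $\Q$-Cartier, and we may assume that it equals $\frac1N\Div(h)$ with $h\in R$.

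For every geometric point $s$ of $T$, the map $\sigma$ induces a $p^{-1}$-linear map $\phi_s$ on the coordinate ring $R_s$ of $X_s$. Explicitly, if $\sigma(r)=\sum r_i\otimes c_i$, then
\begin{equation}\label{eq:phis}
\phi_s(r\otimes b)=\sum r_i\otimes(b\,c_i(s))^{1/p}.
\end{equation}
We have $\phi_s(1)=1$ and $\Delta_{\phi_s}=\Delta_s+\frac1N\Div(h_s)$. By Lemma~\ref{lem:logdisc}, every divisor $E$ over $X_s$ satisfies
\begin{equation}\label{eq:fiberA}
A_{X_s,\Delta_s}(E)=a_{\phi_s}(\ord_E)+\tfrac1N\ord_E(h_s)\in\tfrac1{N(p-1)}\Z_{\ge0}.
\end{equation}

Let $Z\subseteq X$ be the union of the non-smooth loci of $X\to T$ and $\Supp\Delta\to T$. After shrinking $T$, each $Z_s$ has codimension at least two in $X_s$, and the coefficients of $\Delta_s$ are less than one. In particular, $(X_s,\Delta_s)$ is terminal outside $Z_s$. Choose $0\ne c\in R$ vanishing on $Z\cup\Supp\Delta_\sigma$, and shrink $T$ so that $c_s\ne0$ for all $s$.

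Let $\mu>0$ be the least log discrepancy of an exceptional divisor over $X_{\bar\eta}$, with $\mu=\infty$ if there is none. Call an exceptional divisor over a geometric fiber \emph{bad} if its log discrepancy is at most one and less than $\mu$. It suffices to show that a general closed fiber has no bad divisor.

\textbf{Step 2: The limit valuation.}
Suppose that there is a bad divisor $E_s$ over $X_s$ for every $s$ in a dense set $\Sigma$ of closed points. Choose an ultrafilter $\sU$ on $\Sigma$ containing $\Sigma\cap T^\circ$ for every nonempty open subset $T^\circ\subseteq T$. Below, ``almost all'' refers to $\sU$. By \eqref{eq:fiberA}, the log discrepancy of $E_s$ has the same value $A$ for almost all $s$.

The ultrapower $\Lambda=k^\Sigma/\sU$ is algebraically closed, and evaluation at the points of $\Sigma$ embeds $C$ in $\Lambda$. The resulting fiber $X_\Lambda=\Spec R_\Lambda$ is a base change of $X_{\bar\eta}$. By Lemma~\ref{lem:smooth}, it is klt and has no bad divisor. Write $\phi=\phi_\Lambda$. There is a natural ring homomorphism
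\[
R_\Lambda=R\otimes_C\Lambda\longrightarrow\prod\nolimits_{\sU}R_s,\qquad g\longmapsto(g_s).
\]
By \eqref{eq:phis}, we have $\phi(g)_s=\phi_s(g_s)$ for almost all $s$.

The center of $E_s$ lies in $Z_s$, so $n_s\coloneqq\ord_{E_s}(c_s)\ge1$. Define
\[
w(g)=\lim_{\sU}\frac{\ord_{E_s}(g_s)}{n_s}\in[0,\infty],\qquad\alpha=\lim_{\sU}\frac{A}{n_s}.
\]
Then $w$ is a semivaluation on $R_\Lambda$ that is trivial on $\Lambda$, and $w(c)=1$. Passing to the limit in \eqref{eq:fiberA} and \eqref{eq:aphi} gives
\begin{equation}\label{eq:limit}
w(g)+\tfrac{p-1}Nw(h)\le p\,w(\phi(g))+(p-1)\alpha\qquad(g\in R_\Lambda).
\end{equation}

The prime ideal $P=\{w=\infty\}$ therefore satisfies $\phi(P)\subseteq P$, and $c\notin P$. The ring $R_\Lambda[1/c]$ is regular, hence strongly $F$-regular, and $\Delta_\phi$ is zero on its spectrum. So it has no nonzero proper $\phi$-stable ideal, and $P=0$. Thus $w$ extends to a real valuation of the function field $K$ of $X_\Lambda$. Multiplying by $p$th powers, we see that \eqref{eq:limit} holds for all $g\in K$.

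\textbf{Step 3: The case $\lim_{\sU}n_s=n<\infty$.}
Here $nw$ takes integer values. By \eqref{eq:limit}, the supremum defining $a_\phi(w)$ is finite, so it is attained. By Lemma~\ref{lem:abhyankar}, $w$ is Abhyankar of rational rank one. Hence $nw=m\ord_E$ for a divisor $E$ over $X_\Lambda$ and an integer $m\ge1$. Every element of the ideal of $Z$ has positive value, so $E$ is exceptional. By \eqref{eq:fiberA} and \eqref{eq:limit},
\[
mA_{X_\Lambda,\Delta_\Lambda}(E)=n\bigl(a_\phi(w)+\tfrac1Nw(h)\bigr)\le n\alpha=A.
\]
Thus $E$ is bad, a contradiction.

\textbf{Step 4: The case $\lim_{\sU}n_s=\infty$.}
Here $\alpha=0$. Taking $g=1$ in \eqref{eq:limit} gives $w(h)=0$, and the supremum defining $a_\phi(w)$ is attained at $1$. So $w$ is again Abhyankar. Take a model $Y$ and parameters $y_1,\dots,y_r$ at the center $y$ of $w$ as in the theorem of Knaf and Kuhlmann. Write $w_\beta$ for the monomial valuation with weights $\beta\in\R^r_{>0}$. Then $w=w_{\beta_0}$, where the entries of $\beta_0$ are linearly independent over $\Q$.

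Choose a Frobenius splitting $\Phi$ of $\sO_{Y,y}$ with $\Delta_\Phi=\Div(y_1\cdots y_r)$, and write $\phi=\Phi(u\,\cdot\,)$ with $u\in K^\times$. Since $\phi(1/u)=1$, the inequality \eqref{eq:limit} gives $w(u)\ge0$. Consider
\[
\theta(\beta)=\frac{w_\beta(h)}N-\frac{w_\beta(u)}{p-1}.
\]
Near $\beta_0$, this is a linear form with rational coefficients, and $\theta(\beta_0)\le0$. By linear independence, either this linear form is zero or $\theta(\beta_0)<0$. In both cases, $\theta(\beta)\le0$ for some $\beta\in\Q^r_{>0}$.

For this $\beta$, we have $w_\beta=b\ord_E$, where $b>0$ and $E$ has log discrepancy zero with respect to $\Div(y_1\cdots y_r)$. Hence $a_\Phi(w_\beta)=0$ by Lemma~\ref{lem:logdisc}. Now \eqref{eq:twist} and \eqref{eq:fiberA} give $bA_{X_\Lambda,\Delta_\Lambda}(E)=\theta(\beta)\le0$. This is impossible because $(X_\Lambda,\Delta_\Lambda)$ is klt.
\end{proof}

\section{Bertini theorems}\label{sec:bertini}

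\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:B}]
A general hyperplane avoids any given finite set, so we may remove the finitely many excluded points. Let $\sH\subseteq X\times(\PP^N)^\vee$ be the universal hyperplane section, and let $\Delta_\sH$ be the pullback of $\Delta$. Since $\sH\to X$ is a projective bundle, Lemma~\ref{lem:smooth} shows that $(\sH,\Delta_\sH)$ is klt with
\[
\discrep(\sH,\Delta_\sH)\ge\min\{0,\discrep(X,\Delta)\},
\]
and that it is terminal if $(X,\Delta)$ is. Let $\sH_\eta$ be the generic fiber of $\sH\to(\PP^N)^\vee$, and let $k'$ be its ground field. By the classical Bertini theorems, $\sH_\eta$ is geometrically irreducible, and the generic hyperplane section of every smooth locally closed subvariety of $\PP^N$ is smooth over $k'$.

\begin{cl}
Let $y\in\sH_\eta$ lie over $x\in X$. If a pair $(\sO_{X,x},\Delta^+)$ is $F$-pure at level one, then its pullback to $\Spec\sO_{\sH_\eta,y}$ is $F$-pure over $k'$.
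\end{cl}
\begin{proof}[Proof of the claim]
Put $R=\sO_{X,x}$, $B=\sO_{\sH_\eta,y}$, $S=B\otimes_{k'}k'^{1/p}$, and $D=\lceil(p-1)\Delta^+\rceil$. The ring $S$ is a local ring of the divisor $\sum b_i^px_i=0$ in $X\times\PP^N$, where the $x_i$ and $b_i$ are homogeneous coordinates on the two factors. This divisor is flat over $X$. The closed fiber of $R\to S$ is a local ring of the generic hyperplane section of the smooth locus of $\overline{\{x\}}$, after base change to $k'^{1/p}$. Hence it is regular. Lemma~\ref{lem:ascent} gives a $p^{-1}$-linear map $R(D)\otimes_RS\to S$ sending $1$ to $1$. Restrict it to $R(D)\otimes_RB$ and identify $S$ with $B\otimes_{k',F}k'$. This is the splitting required in Definition~\ref{def:relative}.
\end{proof}

By the claim and Lemma~\ref{lem:levelone}(1), the generic fiber of $(\sH,\Delta_\sH)$ is F-pure over $k'$. Assertion (1) now follows from Proposition~\ref{prop:spread}.

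For (2), the same proposition reduces us to showing that the geometric generic fiber is terminal. Suppose that $\bar E$ is an exceptional divisor over it with log discrepancy at most one. Let $E$ be the exceptional divisor over $\sH_\eta$ below $\bar E$, let $y$ be its center, and let $x\in X$ be the image of $y$. Over the generic point of $X$, the geometric generic fiber is smooth and has no boundary. So $x$ is not the generic point.

By Lemma~\ref{lem:levelone}(2), there is a divisor $\Delta^+=\Delta+\frac1m\Div(h)$, with $h\in\m_x$ and $m>0$, such that $(\sO_{X,x},\Delta^+)$ is $F$-pure at level one. The log discrepancy of $\bar E$ with respect to the pullback of $\Delta^+$ is less than one. By the claim, Theorem~\ref{thm:basechange} applies to the pullback of this pair to $\Spec\sO_{\sH_\eta,y}$. Thus $E$ and $\bar E$ have the same log discrepancy with respect to $\Delta^+$, and $\ord_E(h)=\ord_{\bar E}(h)$. They therefore have the same log discrepancy with respect to $\Delta$. This contradicts the terminality of $(\sH,\Delta_\sH)$.
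\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The generic fiber $X_\eta$ is normal and proper with $H^0(X_\eta,\sO_{X_\eta})=k(T)$, so it is geometrically irreducible. By the proof of Lemma~\ref{lem:levelone}(1), the map $\sO_X\to F_*\sO_X(\lceil(p-1)\Delta\rceil)$ splits globally, and the splitting restricts to $X_\eta$. By Lemma~\ref{lem:global}, the generic fiber is $F$-pure over $k(T)$. We conclude by Proposition~\ref{prop:spread}.
\end{proof}

\subsection{\texorpdfstring{$F$}{F}-pure terminal singularities}
We finish by showing that Theorem~\ref{thm:B}(2) is false if strong $F$-regularity is replaced by $F$-purity.

\begin{eg}\label{eg:terminal}
Let $k$ be algebraically closed of characteristic $3$, and put
\[
(m_0,\dots,m_7)=(3,3,20,20,20,15,15,12).
\]
Let $X\subseteq\mathbb G_m^8\times\A^8\subseteq\PP^{16}$ be the hypersurface
\[
\sum_{i=0}^7t_ix_i^{m_i}+x_0x_1\cdots x_7=0.
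\]
Differentiating with respect to the $t_i$ shows that $X$ is smooth outside $\{x=0\}$, so $X$ is normal. The square of the equation is congruent to $(x_0\cdots x_7)^2$ modulo $(x_0^3,\dots,x_7^3)$. Hence $X$ is $F$-pure by Fedder's criterion.

We check that $X$ is terminal. Since $\sum1/m_i=31/30$, the monomial $x_0\cdots x_7$ is integral over the ideal $\mathfrak a=(x_0^{m_0},\dots,x_7^{m_7})$. Let $W\to\A^8$ be a toric log resolution of $\mathfrak a$ that is an isomorphism outside the origin. The strict transform of $X$ in $\mathbb G_m^8\times W$ has local equations $\sum t_ig_i+g=0$, where $g$ and the $g_i$ are functions on $W$ and some $g_i$ is a unit. It is therefore smooth over $W$, and it resolves $X$. An exceptional divisor lying over the toric divisor with weights $w\in\Z^8_{>0}$ has discrepancy $\sum w_i-1-n$, where $n=\min_im_iw_i$. So it suffices to show that
\[
\sum_{i=0}^7\lceil n/m_i\rceil\ge n+2\qquad\text{for all }n\ge1.
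\]
For $n>30$, this follows from $31n/30>n+1$. On the ranges $[1,12]$, $[13,15]$, $[16,20]$, and $[21,30]$, the sum $3\lceil n/20\rceil+2\lceil n/15\rceil+\lceil n/12\rceil$ is at least $6$, $7$, $9$, and $12$, respectively. It is thus at least $n/3+2$, and the remaining two terms contribute at least $2n/3$.

Now suppose that general hyperplane sections of $F$-pure terminal varieties were always terminal. They are also $F$-pure by \cite{SZ13}, so we could cut $X$ eight times. We would obtain a terminal section $Y$ by a linear space of the form $t_i=\tau_i^3+\ell_i(x)$, where $\tau_i\in k^\times$ and the $\ell_i$ are linear forms. With $y=\tau_0x_0+\tau_1x_1$, the equation of $Y\subseteq\A^8$ is
\[
y^3+\ell_0x_0^3+\ell_1x_1^3+\sum_{i=2}^7(\tau_i^3+\ell_i)x_i^{m_i}+x_0x_1\cdots x_7=0.
\]
Give the coordinates $(y,x_1,\dots,x_7)$ the weights $(20,19,3,3,3,4,4,5)$, whose sum is $61$. Then $x_0$ has weighted order $19$, every linear form has weighted order at least $3$, and the equation has weighted order $60$. The weighted blow-up $\pi\colon V\to\A^8$ and the strict transform $\widetilde Y$ therefore satisfy
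\[
K_V+\widetilde Y=\pi^*(K_{\A^8}+Y).
\]
Since the different is effective, every exceptional divisor on the normalization of $\widetilde Y$ has discrepancy at most zero over $Y$. Such a divisor exists, because $\widetilde Y$ meets the exceptional divisor of $\pi$ in a hypersurface. Hence $Y$ is not terminal, a contradiction.
\end{eg}

\end{document}
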